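\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\K}{\mathbb{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\reg}{reg}

\begin{document}

\title[Deciding linkage in every codimension]{Decidability of linkage and a Lazarsfeld--Rao theorem in every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Complete intersection liaison in codimension two rests on two theorems. Rao's theorem determines when two ideals are linked, and the Lazarsfeld--Rao property describes each class in terms of its minimal members.

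In this paper we treat both problems in every codimension, for arbitrary unmixed ideals of a power series ring over an algebraically closed field of characteristic zero. We show that the successive generic links of an ideal stabilize, and we deduce an algorithm that decides whether two ideals lie in the same linkage class. We then prove that links of least multiplicity always lead to a minimal member of an even linkage class, and that any two minimal members are joined by such links. For a large family of projective schemes the algorithm also decides liaison by homogeneous complete intersections. We apply this to toric ideals of graphs.
\end{abstract}

\maketitle

\section{Introduction}

Two ideals $I$ and $J$ of height $c$ are \emph{directly linked} if $C:I=J$ and $C:J=I$ for some complete intersection $C$ of height $c$. The equivalence relation generated by direct links is called \emph{linkage}, or complete intersection liaison, and an ideal linked to a complete intersection is \emph{licci}. For $c=2$ the theory is essentially complete. The licci ideals of a regular local ring are the Cohen--Macaulay ones \cite{PS}. Rao \cite{Ra} gave a necessary and sufficient condition for two subschemes to be linked (see \cite{Na} for the local form). Finally, each even class has the \emph{Lazarsfeld--Rao property}: its members of least degree form one irreducible family, and the other members are obtained from these by steps that raise the degree, followed by a deformation \cite{BBM,LR,MDP}.

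Extending this picture to $c\geq 3$ is a central problem of liaison theory (see \cite{MN02}). One response has been to allow Gorenstein ideals as links \cite{KMMNP}. Klein and Rajchgot \cite{KR} obtained such links from geometric vertex decompositions. Cummings, Da Silva, Rajchgot and Van Tuyl \cite{CDRV} used their method to show that many toric ideals of graphs are \emph{glicci}, that is, in the Gorenstein liaison class of a complete intersection. A recent preprint of Somasundaram \cite{So} treats Cohen--Macaulay ideals of small dimension and Cohen--Macaulay monomial ideals. These results show that Gorenstein liaison classes are very large. They do not address the two original questions: when are two given ideals linked, and what is the structure of a linkage class?

Most of what is known about these questions for $c\geq 3$ concerns the licci class. Huneke and Ulrich \cite{HU87,HU88} showed that a licci ideal becomes a complete intersection after sufficiently many generic links; see also \cite{CLU}, where the links are minimal reductions. This does not say when to stop if the ideal is not licci. They also gave an algorithm for the licci property of monomial ideals of finite colength \cite{HU07}. Guerrieri, Ni and Weyman \cite{GNW} characterized the licci ideals of codimension three by means of higher structure maps. For the other classes there are invariants that separate some of them (e.g.\ see \cite{GNW,JM,KMMNP,PU}). We are not aware of an earlier procedure that decides linkage, even for ideals of finite colength in three variables.

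We answer both questions in the ring $R=\K[[z_1,\ldots,z_r]]$, where $\K$ is algebraically closed of characteristic zero. The codimension is arbitrary, and the ideals need not be Cohen--Macaulay. Our main result is the following.

\begin{theorem}[Theorem \ref{algorithm}]\label{introalg}
Let $\K=\overline{\mathbb{Q}}$. There is an algorithm which, given polynomial generators of two unmixed ideals of $R$ of the same height, decides whether they are linked, and whether they are evenly linked.
\end{theorem}

The difficulty is that a chain of links between two ideals might have to be very long. We bound its length by numbers that depend on the two ideals separately.

\begin{theorem}[Lemma \ref{stoppingexists} and Theorem \ref{meet}]\label{introbound}
To every unmixed ideal $I$ of $R$ one can attach an integer $n(I)$ such that any two linked ideals $I$ and $J$ are joined by at most $n(I)+n(J)+1$ direct links.
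\end{theorem}

To prove this, we associate to each chain of links starting at $I$ a submodule of the normal module $\Hom_R(I,R/I)$. By the ascending chain condition, some chain has the largest such submodule. We show that the deformations of this one chain reach every ideal that is reached by deforming any other chain with the same ends. It follows that the generic links of $I$ stabilize. The generic links of two linked ideals must then meet.

We next describe the structure of a class. An ideal $I$ is \emph{minimal} if the multiplicity $e(R/I)$ is least in its even linkage class. A \emph{minimal link} of $I$ is a link by a complete intersection $C\subseteq I$ for which $e(R/C)$ is as small as possible.

\begin{theorem}[Theorem \ref{LR}]\label{introLR}
Let $I$ be an unmixed ideal of $R$.
\begin{enumerate}
\item If $I$ is not minimal, then any two successive minimal links take $I$ to an ideal of smaller multiplicity.
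\item Any two minimal ideals of an even linkage class are joined by a chain of minimal links, and they belong to an irreducible family of minimal ideals of that class.
\end{enumerate}
\end{theorem}

\noindent
The analogue of (1) for homogeneous links of least degree is false, both for licci ideals \cite{HMNU} and in codimension two \cite{MN08}. Theorem \ref{introLR} shows that this failure disappears when the links are not required to be homogeneous.

For subschemes of $\mathbb{P}^n$, linkage of the completed cones is necessary for liaison by homogeneous complete intersections, but it is not always sufficient. We do not decide the homogeneous relation in general. We do decide it for \emph{balanced} schemes. These are the schemes linked by $c$ hypersurfaces of one degree $\delta$ to a residual scheme, in such a way that neither of the two lies on a hypersurface of degree less than $\delta$.

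\begin{theorem}[Theorem \ref{projective}]
Two balanced subschemes of $\mathbb{P}^n$ are in the same complete intersection liaison class if and only if their completed cones are linked.
\end{theorem}

\noindent
This applies to every Cohen--Macaulay toric ideal $I_G$ that is generated by quadrics and whose quotient has regularity at most $c-2$. It shows that many of the ideals proved to be glicci in \cite{CDRV} lie in distinct linkage classes (Corollary \ref{quadrics} and Example \ref{graphs}).

\medskip
\noindent{\bf Outline of the paper.} Section 2 contains the background on chains of links, together with a base change lemma that needs no Cohen--Macaulay hypothesis. In Section 3 we study deformations of chains. Theorems \ref{introalg} and \ref{introbound} are proved in Section 4, and Theorem \ref{introLR} in Section 5. Section 6 is about projective schemes and toric ideals of graphs.

\medskip
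\noindent{\bf Remark on the field $\K$.} Characteristic zero is used only once, when we differentiate in the proof of Theorem \ref{lifting}. We need $\K$ to be algebraically closed in Section 4, where we intersect constructible sets. In Theorem \ref{introalg}, the field $\overline{\mathbb{Q}}$ can be replaced by any computable algebraically closed field of characteristic zero.

\section{Chains of links}

Throughout, $\K$ is algebraically closed of characteristic zero and $c\geq 1$ is fixed. In this section and the next, $R$, $R'$ and $R''$ denote Noetherian Gorenstein $\K$-algebras.

\subsection{Conventions}
An ideal is \emph{unmixed} if all of its associated primes have height $c$. A \emph{complete intersection} is an ideal of height at least $c$ that is generated by $c$ elements. The unit ideal satisfies both definitions. If $I$ is unmixed and $C\subseteq I$ is a complete intersection, then $C:I$ is unmixed and $C:(C:I)=I$ by \cite{PS}.

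\begin{definition}
A \emph{chain} of length $n$ from $I_0$ to $I_n$ is a sequence
\[
\gamma=(I_0,C_1,I_1,\ldots,C_n,I_n)
\]
of unmixed ideals $I_i$ and complete intersections $C_i$ with $C_i:I_{i-1}=I_i$ and $C_i:I_i=I_{i-1}$. We call $I_n$ the \emph{end} of $\gamma$. Two ideals are \emph{linked} if they are joined by a chain, and \emph{evenly linked} if they are joined by a chain of even length.
\end{definition}

We write $\gamma^{-1}$ for the reverse of $\gamma$, and $\gamma\delta$ for $\gamma$ followed by $\delta$. Given a map $R\to R'$, the sequence of extended ideals is denoted by $\gamma R'$.

\begin{remark}
The ideals directly linked to the unit ideal are the complete intersections. In a local ring, any two proper complete intersections are joined by chains of proper ideals of both parities. Admitting the unit ideal therefore does not change which proper ideals are linked or evenly linked.
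\end{remark}

\subsection{Base change}
Let $u=(u_1,\ldots,u_p)$ generate an unmixed ideal $I$, and let $H^c(u;R)$ be the $c$-th Koszul cohomology of $u$. Its elements are represented by linear maps $\Delta:\bigwedge^cR^p\to R$. We use the following standard description of a link.

\begin{lemma}\label{koszul}
Suppose that $w_1,\ldots,w_c\in R^p$ are mapped by $u$ to generators of a complete intersection $C$. Then $\Delta\mapsto\Delta(w_1\wedge\cdots\wedge w_c)$ induces an isomorphism $H^c(u;R)\cong (C:I)/C$.
\end{lemma}

\begin{proof}
The $w_i$ define a map of Koszul complexes lifting $R/C\to R/I$. Both ideals have grade at least $c$, so their $c$-th Koszul cohomologies are naturally $\Ext^c(R/C,R)=R/C$ and $\Ext^c(R/I,R)$ (see \cite[Theorem 1.6.16]{BH}). Our map is therefore the natural map $\Ext^c(R/I,R)\to\Ext^c(R/C,R)$, which is the inclusion of $\Hom(R/I,R/C)$ in $R/C$.
\end{proof}

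In the next lemma, the map $R'\to R''$ is not assumed to be flat.

\begin{lemma}\label{basechange}
Let $R'\to R''$ be a map of flat $R$-algebras, let $I\subseteq R$ be unmixed, and let $\gamma$ be a chain in $R'$ that starts at $IR'$. If every $C_iR''$ has height at least $c$, then $\gamma R''$ is a chain.
\end{lemma}

\begin{proof}
Fix generators $u^{(i)}$ of $I_i$, with $u^{(0)}$ taken from $R$. We show by induction on $i$ that $I_iR''$ is unmixed and that
\begin{equation}\label{onto}
H^c(u^{(i)};R')\otimes_{R'}R''\longrightarrow H^c(u^{(i)};R'')
\end{equation}
is onto. For $i=0$, both claims follow from the flatness of $R''$ over $R$.

Assume the claims for $i-1$. Lemma \ref{koszul} gives
\[
C_iR'':I_{i-1}R''=(C_i:I_{i-1})R''=I_iR''.
\]
So $I_iR''$ is unmixed, and $C_iR'':I_iR''=I_{i-1}R''=(C_i:I_i)R''$. By Lemma \ref{koszul} again, this last equality says that \eqref{onto} is onto. The two colon formulas also show that $\gamma R''$ is a chain.
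\end{proof}

\subsection{Generic chains}
We recall the generic links of Huneke and Ulrich \cite{HU87}. Let $I_0=I$ be an unmixed ideal of $R$. Once $I_{i-1}$ is defined, choose a column $u^{(i-1)}$ of its generators, and adjoin a matrix $T_i$ of new variables with $c$ rows. The entries of $T_iu^{(i-1)}$ generate a complete intersection $C_i$, and we put $I_i=C_i:I_{i-1}$. After $n$ steps we have the \emph{generic chain} $\Gamma_n$ in $R[T]$, where $T=(T_1,\ldots,T_n)$ consists of $M_n$ variables.

For an $R$-algebra $R'$ and $t\in (R')^{M_n}$, the substitution $T=t$ gives a sequence $\Gamma_n(t)$ of ideals $C_i(t)$ and $I_i(t)$ of $R'$. We call $t$ \emph{regular} if every $C_i(t)$ has height at least $c$.

Suppose that $R$ is local, and let $\s=s_1,\ldots,s_m$ be variables. A \emph{deformation} of a chain $\gamma$ starting at $I$ is a chain in $R[[\s]]$ that starts at $IR[[\s]]$ and becomes $\gamma$ when $\s=0$. Thus the first ideal of a deformation is always held constant.

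\begin{lemma}\label{generic}
Let $I$ be an unmixed ideal of $R$.
\begin{enumerate}
\item If $R'$ is flat over $R$, then the chains of length $n$ starting at $IR'$ are the sequences $\Gamma_n(t)$ with $t\in (R')^{M_n}$ regular.
\item The regular points of $\K^{M_n}$ are Zariski dense.
\item If $R$ is local and $t\in R^{M_n}$ is regular, then the deformations of $\Gamma_n(t)$ are the sequences $\Gamma_n(t')$ with $t'\in R[[\s]]^{M_n}$ and $t'(0)=t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A regular $t$ gives a chain by Lemma \ref{basechange}. Conversely, suppose that the first $i-1$ links of a chain are given by $t_1,\ldots,t_{i-1}$. The next complete intersection lies in $I_{i-1}(t)$, and expressing its generators in terms of $u^{(i-1)}(t)$ gives $t_i$.

(2) By prime avoidance, the rows of $t_1,t_2,\ldots$ can be chosen one at a time, each outside a finite union of proper subspaces.

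(3) If $t'(0)=t$, then either $C_i(t')$ is the unit ideal, or its generators together with $\s$ form a regular sequence. So $t'$ is regular and gives a deformation.

Conversely, take a deformation of $\Gamma_n(t)$. The variable $s_m$ is a non-zero-divisor modulo each of its complete intersections, and hence modulo each of its ideals. Setting $s_m=0$ gives another deformation, by Lemma \ref{basechange}. It follows by induction that $Q\cap\langle\s\rangle=\langle\s\rangle Q$ for each ideal $Q$ of the deformation. Now suppose that $t'_1,\ldots,t'_{i-1}$ have been found, and lift the entries of $t_iu^{(i-1)}(t)$ to the $i$-th complete intersection. The lifts generate it, by Nakayama's lemma. They differ from the entries of $t_iu^{(i-1)}(t')$ by elements of $\langle\s\rangle I_{i-1}(t')$, and this gives $t'_i$.
\end{proof}

\section{Deformations of chains}

That links can be deformed along with an ideal goes back to Buchweitz \cite{Bu}. In this section we find one chain whose deformations account for those of all other chains. The proof integrates an infinitesimal statement, as in the homotopy method of singularity theory. Our full chains are analogous to the bi-submersions used by Androulidakis and Skandalis \cite{AS} for singular foliations.

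\subsection{Infinitesimal deformations}
Put $R_j=R[s]/\langle s^{j+1}\rangle$. We also write $R[\eps]$ for $R_1$. A \emph{flat lift} of an ideal $Q\subseteq R$ is an ideal $\widetilde Q\subseteq R_j$ with image $Q$ in $R$ such that $R_j/\widetilde Q$ is flat over $\K[s]/\langle s^{j+1}\rangle$. Let $N(Q)=\Hom_R(Q,R/Q)$. For $j\geq 1$ and $\varphi\in N(Q)$, the \emph{twist} of $\widetilde Q$ by $\varphi$ is
\[
\widetilde Q^{\varphi}=\{a+s^jb \mid a\in\widetilde Q,\ \text{$b\in R$ represents $\varphi(a|_{s=0})$}\}.
\]
The twists of $\widetilde Q$ are exactly the flat lifts that have the same image as $\widetilde Q$ in $R_{j-1}$ (see \cite[Theorem 6.2]{Ha}).

\begin{lemma}\label{flat}
\begin{enumerate}
\item If $I\subseteq R$ is unmixed, then every chain in $R_j$ that starts at $IR_j$ consists of flat lifts of the ideals of a chain in $R$.
\item Let $(I,C,I')$ be a chain in $R$, and let $\widetilde I,\widetilde C,\widetilde I'$ be flat lifts with $\widetilde I\,\widetilde I'\subseteq\widetilde C$. Then $(\widetilde I,\widetilde C,\widetilde I')$ is a chain.
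\end{enumerate}
\end{lemma}

\begin{proof}
(1) The images in $R$ form a chain by Lemma \ref{basechange}. Consider one link $(\widetilde I,\widetilde C,\widetilde I')$, with image $(Q,C,Q')$. The lift $\widetilde C$ is flat, since locally it is generated by lifts of a regular sequence or is the unit ideal. Suppose that $a\in R$ and $s^ja\in\widetilde I'$. Then $s^ja\widetilde I\subseteq\widetilde C$, so $aQ\subseteq C$, and so $a\in Q'$. Thus the kernel of $s^j$ on $R_j/\widetilde I'$ is the image of $s$, which is equivalent to flatness.

(2) Lifts of $c$ generators of $C$ generate $\widetilde C$, so $\widetilde C$ is a complete intersection. Let $a\in\widetilde C:\widetilde I$, and suppose that $a\equiv s^ib$ modulo $\widetilde I'$ with $i\leq j$. Then $s^ib\widetilde I\subseteq\widetilde C$. By flatness, $b|_{s=0}$ lies in $C:I=I'$, and hence $a\in\widetilde I'+\langle s^{i+1}\rangle$. By induction, $a\in\widetilde I'$. So $\widetilde C:\widetilde I=\widetilde I'$, and the other equality follows by symmetry.
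\end{proof}

\begin{definition}
Let $\gamma=(I_0,C_1,\ldots,C_n,I_n)$ be a chain in $R$. We let $D(\gamma)$ be the $R$-module of tuples $(\varphi_0,\psi_1,\varphi_1,\ldots,\psi_n,\varphi_n)$, with $\varphi_i\in N(I_i)$ and $\psi_i\in N(C_i)$, such that
\begin{equation}\label{leibniz}
\psi_i(ab)=a\varphi_i(b)+b\varphi_{i-1}(a)\quad\text{in $R/C_i$, for all $a\in I_{i-1}$ and $b\in I_i$.}
\end{equation}
We let $L(\gamma)\subseteq N(I_0)$ be the submodule formed by the entries $\varphi_0$ of those tuples that have $\varphi_n=0$.
\end{definition}

Both modules commute with flat base change. Equation \eqref{leibniz} says precisely that twisting preserves the inclusion $\widetilde I_{i-1}\widetilde I_i\subseteq\widetilde C_i$. Lemma \ref{flat} therefore has the following two consequences.
\begin{itemize}
\item[(D1)] If a chain in $R_j$ consists of flat lifts of the ideals of $\gamma$, then its twist by an element of $D(\gamma)$ is again a chain.
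\item[(D2)] We have $\varphi\in L(\gamma)$ if and only if some chain from $(I_0R[\eps])^{\varphi}$ to $I_nR[\eps]$ reduces to $\gamma$ modulo $\eps$.
\end{itemize}

\begin{lemma}\label{Lonto}
In the situation of Lemma \ref{basechange}, suppose that $R'\to R''$ is onto. Then the map $N(I)\otimes_RR'\to N(I)\otimes_RR''$ takes $L(\gamma)$ onto $L(\gamma R'')$.
\end{lemma}

\begin{proof}
A chain that starts at $I_nR'[\eps]$ can be appended to $\gamma R'[\eps]$. Hence Lemma \ref{basechange} applies to it, both for $R'[\eps]\to R''[\eps]$ and for $R'[\eps]\to R'$. Together with (D2), this shows that $L(\gamma)$ maps into $L(\gamma R'')$.

Conversely, take a chain in $R''[\eps]$ as in (D2). We lift it to $R'[\eps]$ backwards, beginning with $\widetilde I_n=I_nR'[\eps]$. Suppose that $\widetilde I_i$ has been constructed, and let $f_1,\ldots,f_c$ generate $C_i$. The given complete intersection in $R''[\eps]$ is generated by elements $f_l+\eps b_l''$. Choose $f_l+\eps b_l\in\widetilde I_i$. The image of $b_l$ differs from $b''_l$ by an element of $I_iR''$, so after adding an element of $I_i$ to $b_l$ we may assume that they agree. Let $\widetilde C_i$ be generated by the $f_l+\eps b_l$, and put $\widetilde I_{i-1}=\widetilde C_i:\widetilde I_i$. By the first paragraph, this ideal has the required images in $R'$ and in $R''[\eps]$.
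\end{proof}

\subsection{Full chains}
For the rest of this section, $R$ is local.

\begin{definition}
A chain $\gamma$ starting at $I$ is \emph{full} if $L(\delta)\subseteq L(\gamma)$ for every chain $\delta$ starting at $I$.
\end{definition}

\begin{proposition}\label{full}
Let $I$ be an unmixed ideal of $R$.
\begin{enumerate}
\item There is a full chain of positive length starting at $I$.
\item If $\gamma$ is a full chain starting at $I$, and $R'$ is flat over $R$, then $L(\lambda)\subseteq L(\gamma)\otimes_RR'$ for every chain $\lambda$ in $R'$ starting at $IR'$.
\item Every deformation of a full chain is full.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Extending tuples by zero shows that $L(\gamma)$ can only grow when $\gamma$ is prolonged. We claim that also $L(\delta)\subseteq L(\gamma\gamma^{-1}\delta)$ for any chains $\gamma$ and $\delta$ starting at $I$. Let $\varphi\in L(\delta)$, with a chain $\widetilde\delta$ as in (D2). The chain $\widetilde\delta^{-1}$ starts at an ideal extended from $R$. By Lemma \ref{basechange}, any prolongation of it reduces to a chain modulo $\eps$. So we can prolong it, one link at a time, by a lift $\widetilde\gamma$ of $\gamma$. The chain $\widetilde\gamma\widetilde\gamma^{-1}\widetilde\delta$ proves the claim.

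The submodules $L(\gamma)$ of $N(I)$ thus form a directed family. Since $N(I)$ is Noetherian, the family has a largest member.

(2) Let $\theta\in L(\Gamma_n)\subseteq N(I)[T]$. By Lemma \ref{Lonto}, for each regular $t\in\K^{M_n}$ we have $\theta(t)\in L(\Gamma_n(t))\subseteq L(\gamma)$. These $t$ are Zariski dense, so every coefficient of $\theta$ lies in $L(\gamma)$. By flat base change,
\[
L(\Gamma_nR'[T])\subseteq L(\gamma)\otimes_RR'[T].
\]
If $\lambda$ has length $n$, then $\lambda=\Gamma_n(t)$ for some $t\in (R')^{M_n}$. Now apply Lemma \ref{Lonto} to the surjection $R'[T]\to R'$ given by $t$.

(3) Let $\widetilde\gamma$ be a deformation of a full chain $\gamma$. By (2) and Lemma \ref{Lonto}, $L(\widetilde\gamma)$ is a submodule of $L(\gamma)\otimes_RR[[\s]]$ that maps onto $L(\gamma)$. By Nakayama's lemma it is the whole module. So $\widetilde\gamma$ is full, by (2).
\end{proof}

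We now come to the key step of the paper.

\begin{theorem}\label{lifting}
Let $\gamma$ and $\beta$ be chains in $R$ from $I$ to $J$, with $\gamma$ full. For every deformation $\widetilde\beta$ of $\beta$ in $R[[\s]]$, there is a deformation of $\gamma$ in $R[[\s]]$ with the same end as $\widetilde\beta$.
\end{theorem}

\begin{proof}
By Lemma \ref{basechange} and Proposition \ref{full} (3), we can adjoin the variables one at a time. So assume that there is a single variable $s$, and let $\widetilde J$ be the end of $\widetilde\beta$. We construct chains $\gamma_j$ in $R_j$ from $IR_j$ to $\widetilde JR_j$, such that $\gamma_0=\gamma$ and $\gamma_jR_{j-1}=\gamma_{j-1}$.

Suppose that $\gamma_{j-1}$ is given. Prolong $\widetilde\beta R_j$ by lifting $\gamma_{j-1}^{-1}$ one link at a time. This is possible because, by Lemma \ref{basechange}, each ideal so constructed maps onto the corresponding ideal of $\gamma_{j-1}$. We obtain a chain
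\[
\lambda=(\widetilde\beta R_j)\,\delta^{-1},\qquad\text{where } \delta R_{j-1}=\gamma_{j-1}.
\]
By Lemma \ref{flat} (1), its ideals are flat lifts. In particular, $\lambda$ ends at $(IR_j)^{\eta}$ for some $\eta\in N(I)$.

We claim that $\eta\in L(\gamma)$. Consider the map of $R$-algebras
\[
R_j\longrightarrow R_{j-1}[\eps],\qquad s\longmapsto s+\eps .
\]
It is well defined, and it sends $s^j$ to $js^{j-1}\eps$. By Lemma \ref{basechange}, it takes $\lambda$ to a chain in $R_{j-1}[\eps]$. This chain starts at $IR_{j-1}[\eps]$, and it ends at the twist of that ideal by
\[
js^{j-1}\eta\in N(I)\otimes_RR_{j-1}=N(IR_{j-1}).
\]
Modulo $\eps$ it is the chain $\lambda'=\lambda R_{j-1}$, which both starts and ends at $IR_{j-1}$. By (D2) and Proposition \ref{full} (2),
\[
js^{j-1}\eta\in L\bigl((\lambda')^{-1}\bigr)\subseteq L(\gamma)\otimes_RR_{j-1}.
\]
Since $j$ is invertible in $\K$, the claim follows by taking the coefficient of $s^{j-1}$.

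So $D(\gamma)$ contains a tuple whose first entry is $-\eta$ and whose last entry is $0$. Let $\gamma_j$ be the twist of $\delta$ by this tuple. By (D1), it is a chain with the required properties.

Finally, take the inverse limits over $j$ of the ideals of the $\gamma_j$. The limits are ideals of $R[[s]]$ that map onto the ideals of each $\gamma_j$. The colon equalities hold for them, since they hold modulo every power of $s$. By flatness and Nakayama's lemma, the limits of the complete intersections are generated by lifts of the generators of the $C_i$, so they are complete intersections. We obtain a deformation of $\gamma$ that ends at $\widetilde J$.
\end{proof}

\section{Deciding linkage}

From now on, $R=\K[[z_1,\ldots,z_r]]$ with $r\geq c$, and $\m$ is its maximal ideal. We first bound the length of a chain between two linked ideals, and then we turn the bound into an algorithm. We need two approximation theorems. Both concern a finite system of polynomial equations with coefficients in $R$, and a given integer $a$.
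\begin{itemize}
\item[(A1)] There is an $N$ such that every solution modulo $\m^N$ is congruent modulo $\m^a$ to a solution in $R$ (Pfister and Popescu \cite{PP}; see also \cite[Theorem 6.1]{Ar}).
\item[(A2)] If the coefficients are polynomials, then every solution in $R$ is congruent modulo $\m^a$ to a solution in algebraic power series (Artin \cite[Theorem 1.10]{Ar}).
\end{itemize}

A subset of $R^M$ is called \emph{open} if it is the preimage of a Zariski open subset of the affine space $(R/\m^a)^M$, for some $a$. Any two non-empty open sets meet. Given $r-c$ independent linear forms $\x$ and an integer $e$, put
\begin{equation}\label{openset}
U_n(\x,e)=\{t\in R^{M_n}\mid \dim_\K R/(C_i(t)+\langle\x\rangle)\leq e \text{ for } i=1,\ldots,n\}.
\end{equation}
An ideal $Q$ has colength at most $e$ if and only if $Q+\m^{e+1}$ does. So the set \eqref{openset} is open. Its points are regular, and every regular point lies in a set of this form.

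\subsection{Generic links stabilize}
Let $\gamma$ be a chain of length $n\geq 1$. For $m\geq n$, let $\gamma^{(m)}$ be the chain of length $m$ obtained from $\gamma$ by using its last complete intersection $m-n$ more times.

\begin{definition}\label{stopping}
An integer $n\geq 1$ is a \emph{stopping number} for $I$ if there are a chain $\gamma=\Gamma_n(t)$ starting at $I$, a point $t^+\in R^{M_{n+2}}$ with $\Gamma_{n+2}(t^+)=\gamma^{(n+2)}$, and a point $t'\in R[[\s]]^{M_n}$, such that
\begin{equation}\label{certificate}
t'(0)=t\qquad\text{and}\qquad I_n(t')=I_{n+2}(t^++\s).
\end{equation}
Here $\s$ is a list of $M_{n+2}$ variables.
\end{definition}

\begin{lemma}\label{stoppingexists}
Every unmixed ideal of $R$ has a stopping number. In fact, if $\gamma$ is full, then \eqref{certificate} can be solved for $t'$, whatever the choice of $t$ and $t^+$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{lifting} to the deformation $\Gamma_{n+2}(t^++\s)$ of $\gamma^{(n+2)}$, and then use Lemma \ref{generic} (3).
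\end{proof}

Fix $N\geq 1$. The \emph{truncation} of an ideal $Q$ is the subspace $(Q+\m^N)/\m^N$ of $R/\m^N$. The truncation of $I_m(t)$ is the image of a matrix whose entries are polynomial functions of $t$ modulo $\m^N$. Let $d_m$ be its largest dimension. On the open set where this dimension is attained, we have a morphism to a Grassmannian. Let $Y_m$ be the closure of its image, which is irreducible, and put
\[
\mathcal{Y}_{m,N}(I)=(d_m,Y_m).
\]
We order such pairs by setting $(d,Y)\leq(d',Y')$ if $d<d'$, or if $d=d'$ and $Y\subseteq Y'$.

The regular points contain a non-empty open set, so we get the same pair if we use only regular $t$. Thus $\mathcal{Y}_{m,N}(I)$ is determined by the set of ends of the chains of length $m$ that start at $I$. Consequently, if $I$ and $J$ are joined by a chain of length $l$, then
\begin{equation}\label{monotone}
\mathcal{Y}_{m,N}(J)\leq\mathcal{Y}_{m+l,N}(I).
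\end{equation}
In particular, $\mathcal{Y}_{m,N}(I)\leq\mathcal{Y}_{m+2,N}(I)$. For each fixed $N$, these pairs must eventually stabilize. The point of the next result is that they do so at a time that is independent of $N$.

\begin{proposition}\label{stable}
If $n$ is a stopping number for $I$, then $\mathcal{Y}_{m+2,N}(I)=\mathcal{Y}_{m,N}(I)$ for all $m\geq n$ and all $N$.
\end{proposition}

\begin{proof}
We use the notation of Definition \ref{stopping}. By Lemma \ref{generic} (3), a deformation of $\gamma^{(n+2)}$ in one variable $s$ has the form $\Gamma_{n+2}(t^++\sigma)$, where $\sigma$ has entries in $sR[[s]]$. Substituting $\s=\sigma$ in \eqref{certificate} gives a deformation of $\gamma$ with the same end. Applying this to the first $n+2$ links, we see that every deformation of $\gamma^{(m+2)}$ in $R[[s]]$ has the same end as some deformation of $\gamma^{(m)}$.

Write $\gamma^{(m+2)}=\Gamma_{m+2}(v_0)$. Let $v_1$ be any point at which the truncation of $I_{m+2}(v_1)$ has dimension $d_{m+2}$, and put $v(s)=v_0+s(v_1-v_0)$. Then $\Gamma_{m+2}(v(s))$ is a deformation of $\gamma^{(m+2)}$. So
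\[
I_{m+2}(v(s))=I_m(w(s))\quad\text{in } R[[s]]
\]
for some $w(s)\in R[[s]]^{M_m}$. Reduce this equality modulo $\m^N$ and invert $s$. We get an equality of subspaces of $(R/\m^N)\otimes_\K\K((s))$. The left side has dimension $d_{m+2}$, because $v(s)$ is polynomial in $s$ and $v(1)=v_1$. The right side has dimension at most $d_m$. Hence $d_{m+2}=d_m$, and this subspace is a $\K((s))$-point of $Y_m$. The rational curve traced by the truncations of the ideals $I_{m+2}(v(s))$ therefore lies in $Y_m$. This includes its point $s=1$. Since $v_1$ was arbitrary, $Y_{m+2}\subseteq Y_m$.
\end{proof}

The proof of the next theorem is modelled on the classical argument that a connected algebraic group is the product of any two dense constructible subsets. We write $J_m(t)$ for the ideals obtained from the generic chain of $J$.

\begin{theorem}\label{meet}
Let $n$ and $n'$ be stopping numbers for $I$ and $J$, and let $m\geq n$ and $m'\geq n'$. Suppose that $I$ and $J$ are joined by a chain whose length has the parity of $m+m'$. Let $U$ and $U'$ be non-empty open sets of parameters for the generic chains of $I$ and $J$, of lengths $m$ and $m'$ respectively. Then there are regular points $t\in U$ and $t'\in U'$ with
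\[
I_m(t)=J_{m'}(t').
\]
In particular, if $I$ and $J$ are linked, then they are joined by a chain of length at most $n+n'+1$.
\end{theorem}

\begin{proof}
After intersecting with sets of the form \eqref{openset}, we may assume that $U$ and $U'$ consist of regular points. Choose $a$ so that both sets are defined modulo $\m^a$.

The given chain can be prolonged by any even amount, so we may assume that its length $l$ is at least $m+m'$. By \eqref{monotone} and Proposition \ref{stable},
\[
\mathcal{Y}_{m',N}(J)\leq\mathcal{Y}_{m'+l,N}(I)=\mathcal{Y}_{m,N}(I).
\]
By symmetry, the two outer pairs are equal for every $N$. Denote them by $(d,Y)$. The $d$-dimensional truncations coming from $U$ form a dense constructible subset of the irreducible variety $Y$, and so do those coming from $U'$. These two subsets meet. Hence, for every $N$, there are $t\in U$ and $t'\in U'$ with $I_m(t)+\m^N=J_{m'}(t')+\m^N$.

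Let $u$ and $v$ be columns of generators of the generic links $I_m$ and $J_{m'}$. Consider the polynomial system
\begin{equation}\label{system}
u(t)=A\,v(t'),\qquad v(t')=B\,u(t),
\end{equation}
whose unknowns are $t$, $t'$ and the matrices $A$, $B$. We have shown that it has a solution modulo each $\m^N$ with $t\in U$ and $t'\in U'$. By (A1), it has a solution in $R$ with $t\in U$ and $t'\in U'$.

For the last statement, take $m'=n'$, and choose $m\in\{n,n+1\}$ according to parity.
\end{proof}

\begin{remark}
For large even $m$, the sequence $(\mathcal{Y}_{m,N}(I))_{N\geq 1}$ does not depend on $m$. The proof above shows that two ideals are evenly linked if and only if they have the same sequence. So this sequence is a complete invariant of even linkage.
\end{remark}

\subsection{The algorithm}
We make no claim about the running time of the following procedure.

\begin{theorem}\label{algorithm}
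Let $\K=\overline{\mathbb{Q}}$. There is an algorithm which, given polynomials that generate two unmixed ideals $I$ and $J$ of $R$ of the same height, computes stopping numbers for $I$ and $J$, and decides whether $I$ and $J$ are joined by a chain of even length, and whether they are joined by one of odd length.
\end{theorem}

\begin{proof}
Let $P$ be the localization of $\K[z_1,\ldots,z_r]$ at the origin. Colon ideals, heights, and equality of ideals in $P$ and $P[T]$ can be computed with Gr\"obner bases. Since $R$ is faithfully flat over $P$, we can compute generic chains for $I$ and $J$ whose ideals have generators in $\K[z,T]$.

Any finite set of algebraic power series lies in the coordinate ring of a pointed \'etale neighbourhood of the origin. Such rings and their elements can be enumerated. In each of them one can test equalities and compute Taylor expansions to any given order. So if a polynomial system has a solution in algebraic power series that lies in a given open set, then an exhaustive search finds one.

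\smallskip
\noindent\underline{Step 1}: Search for an integer $n$, points $t$ and $t^+$ with entries in $P$, and a point $t'$ with algebraic entries, that satisfy Definition \ref{stopping} for $I$.

We check that the search succeeds. By Proposition \ref{full} (1), there is a full chain in $P$ starting at $I\cap P$. By Proposition \ref{full} (2), it stays full in $R$. Choose $t$ and $t^+$ for it over $P$. By Lemma \ref{stoppingexists}, equations \eqref{certificate} have a solution $t'$ over $\K[[z,\s]]$. These equations amount to a polynomial system over $\K[z,\s]$: write $t'=t+\sum_is_iw_i$ with unknown $w_i$, express the equality of ideals as in \eqref{system}, and clear denominators. By (A2), applied to $\K[[z,\s]]$, there is an algebraic solution.

This yields a stopping number $n$ for $I$. In the same way, find a stopping number $n'$ for $J$.

\smallskip
\noindent\underline{Step 2}: Put $m'=n'$, and choose $m\in\{n,n+1\}$ so that $m+m'$ has the parity being tested. By searching for regular points, find non-empty sets $U$ and $U'$ of the form \eqref{openset} for $I$ and $J$. By Theorem \ref{meet}, a chain of this parity exists if and only if \eqref{system} has a solution in $R$ with $t\in U$ and $t'\in U'$.

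Now run two searches in parallel. The first looks for such a solution in algebraic power series. The second looks for an $N$, large enough that $U$ and $U'$ are defined modulo $\m^N$, for which there is no such solution modulo $\m^N$. For each $N$, this is a question about finitely many polynomial equations and inequations over $\K$, so it is decidable. If a solution exists in $R$, then the first search stops, by (A2). If not, then the second search stops, by (A1).
\end{proof}

\section{Minimal links}

In this section we prove the Lazarsfeld--Rao theorem stated in the introduction. For an unmixed ideal $I$ of $R$, put
\[
\nu(I)=\min\{e(R/C)\mid C\subseteq I\text{ a complete intersection}\},
\]
where the zero ring has multiplicity $0$. A minimal link of $I$ is a link by an ideal $C$ that attains this minimum. For such a $C$ we have $\nu(C:I)\leq\nu(I)$.

Let $\x$ be $r-c$ independent linear forms, and put $\bar R=R/\langle\x\rangle$. When $Q\bar R$ has finite colength, let $e_\x(Q)$ be its Hilbert--Samuel multiplicity; otherwise put $e_\x(Q)=\infty$. For a complete intersection $C$, the number $e_\x(C)$ is the colength of $C\bar R$. It is at least $e(R/C)$, with equality for general $\x$. By lifting a minimal reduction of $I\bar R$ to $I$, we see that $\nu(I)\leq e_\x(I)$ for every $\x$.

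We use two results on integral closure. By a theorem of Rees \cite[Theorem 11.3.1]{SH}, nested ideals of finite colength in $\bar R$ have the same multiplicity if and only if they have the same integral closure. By a theorem of Huneke \cite{Hu} and Itoh \cite{It}, an ideal $\mathfrak{c}$ of $\bar R$ generated by a system of parameters satisfies
\begin{equation}\label{itoh}
\mathfrak{c}\cap\overline{\mathfrak{c}^2}=\mathfrak{c}\,\overline{\mathfrak{c}}.
\end{equation}

We call a link $(I,C,I')$ \emph{$\x$-level} if $0<e_\x(I)=e_\x(C)=e_\x(I')<\infty$. The images of the three ideals in $\bar R$ then have the same integral closure.

\begin{lemma}\label{level}
Let $(I,C,I')$ be $\x$-level, let $e=e_\x(C)$, and let $\mathfrak{a}$ be the integral closure of $C\bar R$. Suppose that a chain starts at $I$ and has $e_\x(C_i)\leq e$ for all $i$. Then all of its links are $\x$-level, and each $C_i\bar R$ has integral closure $\mathfrak{a}$. In particular, $e_\x(C_i)=e$ for all $i$.
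\end{lemma}

\begin{proof}
By induction, it is enough to treat one link, by a complete intersection $C'\subseteq I$ with $e_\x(C')\leq e$. By Rees's theorem, $C'\bar R$ has integral closure $\mathfrak{a}$. We must show that $(C':I)\bar R\subseteq\mathfrak{a}$.

Write $C=\langle f_1,\ldots,f_c\rangle$ and $C'=\langle f'_1,\ldots,f'_c\rangle$. Choose $g_1,\ldots,g_c\in I$ so that all of the ideals
\[
\langle g_1,\ldots,g_i,f_{i+1},\ldots,f_c\rangle\quad\text{and}\quad\langle g_1,\ldots,g_i,f'_{i+1},\ldots,f'_c\rangle
\]
have $e_\x\leq e$. This is possible, since each requirement is a non-empty open condition on the coefficients of the $g_i$. We can thus pass from $C$ to $C'$ by changing one generator at a time. So we may assume that $C=F+\langle f\rangle$ and $C'=F+\langle a\rangle$, where $F$ has $c-1$ generators.

In $R/F$, the elements $f$ and $a$ are non-zero-divisors. The images of $I'$ and $C':I$ in this ring are $fI^{-1}$ and $aI^{-1}$, where $I^{-1}$ is the inverse of the fractional ideal $I/F$. So for each $h\in C':I$ there is a $b\in I'$ with $hf\equiv ab$ modulo $F$.

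Now pass to $\bar R$. There $ab\in C\bar R\cap\mathfrak{a}^2$, and so $ab\in C\mathfrak{a}$ by \eqref{itoh}. Hence $ab\equiv h'f$ modulo $F\bar R$ for some $h'\in\mathfrak{a}$. Since $f$ is a non-zero-divisor on $\bar R/F\bar R$, we conclude that $h\in h'+F\bar R\subseteq\mathfrak{a}$.
\end{proof}

\begin{theorem}\label{LR}
The following are equivalent for an unmixed ideal $I$ of $R$:
\begin{enumerate}
\item[(a)] $I$ is minimal, that is, $e(R/I)\leq e(R/J)$ for all $J$ evenly linked to $I$;
\item[(b)] $\nu(C:I)=\nu(I)$ for some minimal link $C$ of $I$;
\item[(c)] $\nu(I)\leq\nu(J)$ for all $J$ linked to $I$.
\end{enumerate}
Furthermore:
\begin{enumerate}
\item If $I$ is not minimal, then any two successive minimal links take $I$ to an ideal of smaller multiplicity. Any sequence of minimal links from $I$ reaches a minimal ideal in at most $\nu(I)$ steps.
\item Two linked minimal ideals are joined by a chain of minimal links, all of whose ideals are minimal. If they are evenly linked, then they belong to an irreducible family of minimal ideals of their even class.
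\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (c) implies (b). Assume (b), and let $J$ be linked to $I$. We may suppose that $\nu(I)>0$. Take a chain from $I$ to $J$, and prolong it by a minimal link of $J$. Let $C_n$ be this last complete intersection. Choose $\x$ general, so that $e_\x(C)=\nu(I)$ and $e_\x(C_n)=\nu(J)$. By (b), the link $(I,C,C:I)$ is $\x$-level.

The open set $U_n(\x,\nu(I))$ is non-empty, since we can use $C$ for every link. The open set of those $t$ with $e_\x(C_n(t))\leq\nu(J)$ is also non-empty. At a point $t$ of both sets, Lemma \ref{level} gives $\nu(I)=e_\x(C_n(t))\leq\nu(J)$. This proves (c).

Next, let $I$ and $J$ be linked ideals that both satisfy (c), and put $\nu=\nu(I)=\nu(J)$. Apply Theorem \ref{meet} with open sets of the form \eqref{openset}, where $e=\nu$ and $\x$ is general. We can then replace any chain from $I$ to $J$ by one of the same parity in which $e(R/C_i)\leq\nu$ for all $i$. By (c), equality holds. So every link of the new chain is minimal, and all of its ideals satisfy (c).

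Suppose that the new chain has even length $n$. Since $e(R/I_{i-1})+e(R/I_i)=e(R/C_i)=\nu$, we get $e(R/I)=e(R/J)$. Moreover, for general $\x$, both $I$ and $J$ occur among the ideals $I_n(t)$ with $t$ in the irreducible set $U_n(\x,\nu)$, and all of these ideals satisfy (c). This proves (2), once we know that (a) and (c) are equivalent.

Let $Q_0,Q_1,Q_2,\ldots$ be obtained from an unmixed ideal $Q_0$ by successive minimal links. Then
\begin{equation}\label{drop}
e(R/Q_i)-e(R/Q_{i+2})=\nu(Q_i)-\nu(Q_{i+1})\geq 0.
\end{equation}
The inequality is strict unless $Q_i$ satisfies (b). Taking $Q_0=I$ shows that (a) implies (b). We also see that $Q_i$ satisfies (c) for all $i\geq\nu(Q_0)$. If $I$ satisfies (c) and $Q_0$ is evenly linked to $I$, then for large even $i$ the previous paragraph gives $e(R/I)=e(R/Q_i)\leq e(R/Q_0)$. So (c) implies (a). Statement (1) now follows from \eqref{drop}.
\end{proof}

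The minimal member of the licci class is the unit ideal. So $I$ is licci if and only if a sequence of minimal links from $I$ lowers $\nu$ at every step until it reaches $0$.

\begin{example}
In $\K[[x,y,z]]$, the ideal $I=\langle x^2,y^2,z^3,xy,xz,yz\rangle$ has colength $5$ and Hilbert--Samuel multiplicity $9$. A minimal link is given by
\[
C=\langle x(y-z),\ y(x-z),\ x^2+y^2+z^3\rangle,
\]
and $C:I=\m^2$. Now $\nu(\m^2)=8$, and $\langle x^2,y^2,z^2\rangle$ links $\m^2$ to itself. So $\m^2$ is minimal, and $I$ is not licci. Note that $C$ is not homogeneous, although $I$ is.
\end{example}

\section{Projective schemes and toric ideals of graphs}

Let $S=\K[z_1,\ldots,z_r]$ have the standard grading, so that $R$ is its completion. Two homogeneous ideals are \emph{homogeneously linked} if they are joined by a chain of homogeneous ideals of $S$. For $c<r$, this is complete intersection liaison in $\mathbb{P}^{r-1}$.

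\begin{definition}
A homogeneous unmixed ideal $I\subseteq S$ is \emph{balanced} if, for some $\delta\geq 1$, it contains a complete intersection $C$ generated by forms of degree $\delta$ such that neither $I$ nor $C:I$ contains a non-zero form of degree less than $\delta$.
\end{definition}

\begin{theorem}\label{projective}
Two balanced ideals $I$ and $J$ are homogeneously linked if and only if $IR$ and $JR$ are linked. In this case they have the same $\delta$, and the links can all be generated by forms of degree $\delta$. In particular, homogeneous linkage of balanced ideals over $\overline{\mathbb{Q}}$ is decidable.
\end{theorem}

\begin{proof}
A chain in $S$ extends to a chain in $R$. Conversely, suppose that $IR$ and $JR$ are linked. For general $\x$, the image of $C$ in $\bar R$ has integral closure $\m^\delta\bar R$. So the link of $IR$ by $CR$ is $\x$-level, with $e_\x(C)=\delta^c$.

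Consider a point $t$ of the non-empty open set $U_m(\x,\delta^c)$ for $IR$. The inequalities that define this set hold at $t$ for all general choices of $\x$. By Lemma \ref{level}, $C_i(t)\subseteq\m^\delta+\langle\x\rangle$ for all of these choices, and so $C_i(t)\subseteq\m^\delta$. Since $C_i(t)\bar R$ is a reduction of $\m^\delta\bar R$, the initial forms of the generators of $C_i(t)$ form a regular sequence of degree $\delta$. The same argument applies to $JR$. By Theorem \ref{meet}, there is a chain $\gamma$ from $IR$ to $JR$ made of one such chain from each end. By Lemma \ref{level}, the ideal at which they meet has $e_\x=\delta^c$, so the two values of $\delta$ agree.

We degenerate $\gamma$ to its initial forms. Let
\[
\mathcal{R}=R[s,y_1,\ldots,y_r]/\langle z_1-sy_1,\ldots,z_r-sy_r\rangle
\]
be the extended Rees algebra of $\m$. It is Gorenstein, and it is flat over $\K[s,y]$ because $R$ is flat over $\K[z]$. We have $\mathcal{R}[s^{-1}]=R[s,s^{-1}]$ and $\mathcal{R}/\langle s\rangle=\K[y]\cong S$. For an ideal $Q$ of $R$, put $Q^\sharp=Q\mathcal{R}[s^{-1}]\cap\mathcal{R}$. This operation preserves colon ideals and unmixedness, and the image of $Q^\sharp$ in $\K[y]$ is the ideal of initial forms of $Q$.

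If $C_i=\langle f_1,\ldots,f_c\rangle$ is a complete intersection of $\gamma$, then $C_i^\sharp$ is generated by the elements $f_l/s^\delta$, because the initial forms of the $f_l$ form a regular sequence \cite{VV}. By flatness, $(IR)^\sharp=I(y)\mathcal{R}$ and $(JR)^\sharp=J(y)\mathcal{R}$. So $\gamma^\sharp$ is a chain in $\mathcal{R}$ that starts at an ideal extended from $\K[y]$. Apply Lemma \ref{basechange} to the map $\mathcal{R}\to\mathcal{R}/\langle s\rangle$ of flat $\K[y]$-algebras. The result is a homogeneous chain from $I$ to $J$ whose complete intersections are generated in degree $\delta$.
\end{proof}

\begin{remark}
Some hypothesis is needed in Theorem \ref{projective}. By Rao's theorem and its local form \cite{Na,Ra}, two curves in $\mathbb{P}^3$ with Rao modules $\K^2$ and $\K\oplus\K(-1)$ have linked cones, but they are not linked in $\mathbb{P}^3$.
\end{remark}

We finish with ideals generated by quadrics.

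\begin{corollary}\label{quadrics}
Let $I,J\subseteq S$ be ideals of height $c$ generated by quadrics, such that $S/I$ and $S/J$ are Cohen--Macaulay of regularity at most $c-2$. Then $I$ and $J$ are balanced. If $\reg(S/I)\leq c-3$, then $IR$ and $JR$ are linked only if $I=J$.
\end{corollary}

\begin{proof}
Let $C\subseteq I$ be any complete intersection of quadrics. By the mapping cone construction \cite{PS}, the non-zero module $(C:I)/C$ is generated in degrees at least $c-\reg(S/I)\geq 2$. So $I$ is balanced with $\delta=2$, and the same holds for $J$.

Suppose that $\reg(S/I)\leq c-3$. Then the only quadrics of $C:I$ are those of $C$. So a link of $C:I$ by quadrics must use $C$, and it leads back to $I$. If $IR$ and $JR$ are linked, Theorem \ref{projective} now shows that $J=I$, or that $J=C:I$ for some such $C$. The second case is impossible, since $C:I$ is not generated by quadrics.
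\end{proof}

\begin{example}\label{graphs}
Let $G$ be a finite simple graph whose toric ideal $I_G$ has a universal Gr\"obner basis of quadratic binomials. By \cite[Theorem 6.11]{CDRV}, $I_G$ is glicci, and hence Cohen--Macaulay. So Corollary \ref{quadrics} applies to these ideals whenever the bound on the regularity holds.

For a concrete family, let $G$ be the complete bipartite graph $K_{a,b}$ with $2\leq a\leq b$. Then $I_G$ is generated by the $2\times 2$ minors of a generic $a\times b$ matrix. It has height $(a-1)(b-1)$, and its quotient has regularity $a-1$. Each labelling of the edges by $z_1,\ldots,z_{ab}$ gives an ideal of $S$, and these ideals all lie in one Gorenstein liaison class by \cite[Theorem 5.8]{CDRV} and \cite{KR}. If $(a-1)(b-2)\geq 3$, then no two distinct ones are linked, even in $R$.
\end{example}

\end{document}
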